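\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[ruled,vlined]{algorithm2e}

\newtheorem{fact}{Fact}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\DeclareMathOperator{\dist}{dist}
\newcommand{\F}{\mathcal{F}}

\title{Almost Optimal Deterministic Rumor Spreading Without Feedback}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that unique labels alone suffice to spread rumors in almost optimal time. We work in ad hoc radio networks: the network is an unknown directed graph, simultaneous messages collide, and nothing is acknowledged. Every rumor must be delivered to every node reachable from its origin.

For $n$ nodes with labels from a range of size $O(n)$, we give two deterministic protocols. The first needs $O(n\log^4 n)$ rounds on every acyclic network. The second needs $n\,2^{O(\sqrt{\log n\log\log n})}=n^{1+o(1)}$ rounds on every directed network. In both cases, the best previous bound was $\tilde O(n^{3/2})$, even for a single recipient, and $n-1$ rounds are necessary. More generally, for labels from a polynomial range $N$, the optimal time is $\min\{N,n^2\}\cdot n^{o(1)}$. Thus no network is much harder than a star.
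\end{abstract}

\section{Introduction}

A recurring question in rumor spreading is which abilities the nodes need in order to reach the optimal running time. Doerr and Fouz~\cite{DF10} showed that labels are valuable here. With labeled nodes, their push protocol informs a complete graph in $(1+o(1))\log_2 n$ rounds. Besides labels, it relies on four things. Nodes make random choices, every node can call every other node, calls never collide, and the addressee of a call reports whether it was already informed.

We ask what labels achieve when all four are missing. This is the standard model of deterministic \emph{ad hoc radio networks}. A node can only push a message to its out-neighbors in an unknown directed graph. The message arrives at those listening out-neighbors that no other message reaches in the same round. Every node has a rumor, and we want it to reach all nodes to which there is a path. A node receives at most one message per round, so this takes $n-1$ rounds on a star whose edges point to the center.

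Randomized protocols match this bound up to polylogarithmic factors (see~\cite{CCG21}). For deterministic protocols, the best bound was $\tilde O(n^{3/2})$, where $\tilde O$ hides such factors. The main obstacle is the lack of feedback. In an acyclic network, a node never learns anything about the fate of its messages. It cannot tell whether it should keep transmitting, or whether it only disturbs others.

In this work, we close the polynomial gap. The optimal exponent is $1$, both for acyclic and for arbitrary directed networks.

\subsection{The protocol of Chrobak, Costello and G\k{a}sieniec}

Suppose that the labels come from a range of size $O(n)$. A single rumor can be broadcast in $O(n\log^2 n)$ rounds~\cite{CGR02}. Delivering all rumors to one node that everybody can reach is called \emph{information gathering}. It takes $O(n)$ rounds on trees~\cite{CCGK18}. Chrobak, Costello and G\k{a}sieniec~\cite{CCG21} gave the first subquadratic bounds for general networks, namely $O(n^{3/2}\log^3 n)$ in the acyclic case and $\tilde O(n^{3/2})$ otherwise.

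In their protocol for acyclic networks, a node waits until it has heard from all its in-neighbors. It then runs schedules that are guaranteed to get its message past more and more competitors. Against $k\le\sqrt n$ unknown competitors, such a schedule needs about $k^2$ rounds. Hence $\sqrt n$ nodes may hold up a rumor for about $n$ rounds, and there is room for $\sqrt n$ such groups.

For general networks, they combine this with the $\tilde O(n^{4/3})$ protocol of G\k{a}sieniec, Radzik and Xin~\cite{GRX04} for strongly connected networks. That protocol, like the recent one of Wu and Chrobak~\cite{WC26} for sparse networks, repeatedly finds a node with many rumors and broadcasts them to everybody. This step is not available without strong connectivity.

\subsection{Our results}

We prove the following bounds for labels from a range of size $O(n)$.
\begin{itemize}
\item On acyclic networks, $O(n\log^4 n)$ rounds suffice (Theorem~\ref{thm:dag}).
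\item On all directed networks, $n\,2^{O(\sqrt{\log n\log\log n})}$ rounds suffice (Theorem~\ref{thm:general} and Corollary~\ref{cor:linear}).
\end{itemize}
For labels from a polynomial range $N$, the leading factor $n$ becomes $\min\{N,n^2\log N\}$. This is necessary, up to a logarithmic factor, already on stars (Theorem~\ref{thm:lower}).

Both protocols reserve time slots for every node, and let other nodes use these slots only after they have heard from the owner. A rumor that has passed many nodes then has many slots in which the unrelated part of the network is silent.

The first protocol consists of little more than this rule. The difficulty in its analysis is that competing nodes hold different sets of slots, and an adversary can design these sets to cause collisions. We show that doing so for long requires more different sets than there are nodes.

With cycles, this argument fails, since nodes ahead of a rumor can disturb nodes behind it. The second protocol therefore makes the nodes agree on a few sets of slots. They cannot negotiate, because communication is one-way. However, we show that near every node of every directed graph there is a ball all of whose members reach one common node quickly. Such a node can count votes.

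Our schedules are variants of the selectors of~\cite{CGR02,DGV05}, and the last part of the proof of Theorem~\ref{thm:general} follows the broadcast analysis of~\cite{CGR02}. Wu and Chrobak~\cite{WC26} already let transmission times depend on the labels of the rumors that a node holds. The second protocol also uses the network decomposition of Rozho\v{n} and Ghaffari~\cite{RG20}.

\subsection{Disclaimers}

\textbf{Costs other than time:} As in the works on radio networks cited above, we count rounds. We do not bound message sizes, local computation or the number of transmissions. The protocols use fixed families of sets whose existence is shown by a probabilistic argument. These families do not depend on the network.

\medskip\noindent
\textbf{Scope:} Our bounds concern radio networks and are not comparable to the logarithmic bound of~\cite{DF10}. Since the graph is arbitrary, any failures of nodes or links before the start are tolerated. We do not treat failures during the execution. Theorem~\ref{thm:general} includes strongly connected networks, but makes no use of the feedback available there. We do not know whether its factor $n^{o(1)}$ can be made polylogarithmic on all directed networks.

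\section{The Lending Protocol}

The network is a directed graph $G=(V,E)$ without loops. We identify nodes with their labels, so $V\subseteq[N]=\{1,\dots,N\}$. We assume that $|V|\le n\le N\le n^\gamma$ for a constant $\gamma$. A node knows only $n$, $N$, its label and its rumor. Rumors are indivisible and carry the label of their origin.

All nodes start together. In each round, each node either transmits or listens. A listening node receives a message if exactly one of its in-neighbors transmits, and otherwise notices nothing. A protocol \emph{spreads all rumors} if $t$ receives the rumor of $x$ whenever $G$ has a path from $x$ to $t$.

Let $\ell=\lceil\log_2N\rceil+1$, so that $2^\ell>N$. Since $n$ and $N$ are only upper bounds, our protocols may assume that they exceed any given constant.

We need two kinds of schedules. A \emph{strong $(N,m)$-selector} is a sequence of subsets of $[N]$ such that, whenever $v\in X\subseteq[N]$ and $|X|\le m$, one of the sets meets $X$ exactly in $v$. Singletons, or independent random sets of density $1/m$, give strong selectors of length $O(\min\{N,m^2\log N\})$, see~\cite{EFF85}. Fix a strong $(N,n)$-selector $I_1,\dots,I_L$ with
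\[
L\le N\qquad\text{and}\qquad L=O(n^2\log N).
\]
The reader may think of $N=L=n$ and $I_v=\{v\}$.

A \emph{round robin} consists of $L$ rounds. In the $i$-th of them, the nodes in $I_i$ transmit. Thus every node is heard by all its out-neighbors. A \emph{pass} consists of $L$ equally long time intervals called \emph{slots}. The labels in $I_i$ are the \emph{owners} of the $i$-th slot. In each pass, every node $v$ has a slot with no other owner in $V$. For the analysis, we fix one such slot and call it the \emph{private slot} of $v$.

The second schedule is used inside the slots. It has to work whichever slots turn out to be useful.

\begin{fact}\label{fact:table}
There is a table with $N^3$ rows, each a list of the same number $O(\ell^2)$ of subsets of $[N]$, with the following property. If $\emptyset\ne Y\subseteq X\subseteq[N]$ and $|X|\le4|Y|$, then any $|Y|$ distinct rows contain a set $F$ with $F\cap X=\{y\}$ for some $y\in Y$.
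\end{fact}

\begin{proof}
For each $j\le\ell+1$, put $320\ell$ independent random sets of density $2^{-j}$ into each row. Fix $X$ and $Y$, let $m=|Y|$, and choose $j$ with $2|X|\le2^j<4|X|$. A set of density $2^{-j}$ is as desired with probability $m2^{-j}(1-2^{-j})^{|X|-1}\ge1/32$. So $m$ given rows fail with probability at most $e^{-10\ell m}\le N^{-10m}$. There are at most $N^{4m}N^mN^{3m}$ choices of $X$, $Y$ and the rows, and $\sum_{m\ge1}N^{-2m}<1$.
\end{proof}

The lending protocol is given in Algorithm~\ref{alg:lend}. Every message contains all rumors that its sender currently knows.

\begin{algorithm}[ht]
\caption{The lending protocol at node $u$}\label{alg:lend}
\For{epoch $e=1$ \KwTo $4\ell^2$}{
 let $S$ be the set of labels whose rumors $u$ knows now\;
 take part in a round robin\;
 run six passes, with slots numbered $1,\dots,6L$, where slot $i$ has one round for each set $F$ in row $i$ of the table; transmit in this round if the slot has an owner in $S$ and $u\in F$\;
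}
\end{algorithm}

\subsection{Running Time on Acyclic Networks}

\begin{theorem}\label{thm:dag}
On every acyclic network, the lending protocol spreads all rumors in $O(L\log^4n)$ rounds. For $N=O(n)$, these are $O(n\log^4n)$ rounds.
\end{theorem}

Fix a node $x$, and let $K$ be the set of nodes reachable from $x$, including $x$. For $u\in K$, let $S_e(u)$ be the set of nodes in $K$ whose rumors $u$ knows after $e$ epochs. Let
\[
\F_e=\{S_e(u):u\in K,\ x\notin S_e(u)\}.
\]
This family has at most $n$ members, and they are nonempty because $u\in S_e(u)$. We have to show that it becomes empty.

Let $e\ge1$ and $S\in\F_e$. We call $v\in S$ \emph{removable} if some member of $\F_{e-1}$ is contained in $S\setminus\{v\}$. The theorem rests on the following observation.

\begin{fact}\label{fact:removable}
At least half of the elements of $S$ are removable.
\end{fact}

\begin{proof}
Suppose not. Call a slot of epoch $e$ \emph{good} if it is the private slot of an element of $S$ that is not removable. There are more than $3|S|$ good slots. Fix a topological order of $G$.

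Going back in time, we construct an infinite sequence of nodes $w_i\in K$ and times $\tau_i$ in epoch $e$, all after its round robin, such that
\begin{equation}\label{eq:inv}
\text{all nodes of $K$ whose rumors $w_i$ knows at time $\tau_i$ belong to $S$.}
\end{equation}
Let $w_0$ be a node with $S_e(w_0)=S$, and let $\tau_0$ be the end of the epoch.

Given $w_i$ and $\tau_i$, let $X_i$ be the set of in-neighbors of $w_i$ in $K$. By~\eqref{eq:inv}, we have $w_i\ne x$, so $X_i\ne\emptyset$. Each $u\in X_i$ was heard by $w_i$ in the round robin. Hence $S_{e-1}(u)\subseteq S$, and in particular $X_i\subseteq S$. It follows that $S_{e-1}(u)$ belongs to $\F_{e-1}$ and contains every element of $S$ that is not removable. Nodes outside $K$ never know a rumor from $K$. Therefore, the in-neighbors of $w_i$ that may use a good slot are exactly those in $X_i$.

Take the last $|X_i|$ good slots before $\tau_i$. We check below that there are that many. Let $D_i\subseteq X_i$ be the set of nodes that $w_i$ hears in these slots. Then $|D_i|\ge|X_i|/2$. Otherwise, Fact~\ref{fact:table} with $Y=X_i\setminus D_i$ and $X=X_i\cup\{w_i\}$ would give a round in which $w_i$ listens and hears a node of $Y$. Let $w_{i+1}$ be the first node of $D_i$ in the topological order, and let $\tau_{i+1}$ be the beginning of the first of these slots. What $w_{i+1}$ knows at that time reaches $w_i$ by time $\tau_i$, so~\eqref{eq:inv} is preserved.

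All nodes of $D_{i+1}$ precede $w_{i+1}$, and hence all nodes of $D_i$. So the sets $D_0,D_1,\dots$ are disjoint subsets of $S$. The steps before step $i$ thus use at most $\sum_{j<i}2|D_j|\le2|S|$ good slots. More than $|S|\ge|X_i|$ good slots remain, as claimed. The construction never stops, and yields infinitely many disjoint nonempty subsets of $S$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dag}]
Let $e\ge\ell$ and $S\in\F_e$. We claim that $\F_{e-\ell}$ has a member of size at most $\frac45|S|$.

Suppose not, and consider the following random descent from $S$. Choose a removable element $v$ of the current set uniformly at random. Move to a member of the preceding family that is contained in the current set and avoids $v$. After $\ell$ steps, we reach a member of $\F_{e-\ell}$. Every set on the way contains such a member, so it has more than $\frac45|S|$ elements. By Fact~\ref{fact:removable}, each choice is therefore made among more than $\frac25|S|$ elements.

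Fix $S'\in\F_{e-\ell}$ with $S'\subseteq S$. The descent can end in $S'$ only if all $\ell$ chosen elements lie in $S\setminus S'$. This set has fewer than $\frac15|S|$ elements, so the probability is at most $2^{-\ell}<1/n$. But there are at most $n$ possible sets $S'$. This contradiction proves the claim.

If $\F_{4\ell^2}$ were nonempty, $4\ell$ applications of the claim would give a member of $\F_0$ of size at most $(4/5)^{4\ell}n<1$. Hence all nodes of $K$ know the rumor of $x$ after $4\ell^2$ epochs. Each epoch lasts $O(L\ell^2)$ rounds.
\end{proof}

\section{The Voting Protocol}

We now allow cycles. Fix an integer $k\ge1$ and let $C=\lceil n^{1/k}\rceil$. We define procedures $P_0,\dots,P_k$, each of a fixed duration. The aim of $P_i$ is to carry the information of every node to $C^i$ nodes. The procedure $P_0$ does nothing, and the voting protocol is $P_k$ with the rumors as inputs.

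In a run of $P_i$, each node has an input. Every message contains all inputs that its sender has seen in this run. The inputs have no influence on who transmits, and all control information is created anew in each run. Thus all runs of $P_i$ on $G$ have the same pattern of transmissions. Let $H_i$ be the graph on $V$ with an edge from $u$ to $v$ if the input of $u$ reaches $v$ in a run of $P_i$. One run of $P_i$ then acts as one round of collision-free communication along all edges of $H_i$.

All directed graphs in this section have at most $n$ nodes, taken from $[N]$. In such a graph $H$, we write
\[
B_a(u)=\{v:\dist(u,v)\le a\},\qquad B^-_a(u)=\{v:\dist(v,u)\le a\},
\]
and $B_a(U)=\bigcup_{u\in U}B_a(u)$. Note that $u\in B_1(u)$. The subgraph induced by $U$ is $H[U]$.

Algorithm~\ref{alg:vote} builds $P_{i+1}$ from $P_i$. It uses integers $A$, $d$ and $R$ of size $\ell^{O(1)}$, and a fixed rule that selects a set $Z(H)$ of nodes in every directed graph $H$. We specify them in Facts~\ref{fact:centers} and~\ref{fact:ballot} and in~\eqref{eq:radii}. A \emph{ticket} is a pair $(c,Q)$ of a node and a set of nodes. It allows its holders to use the slots of the nodes in $Q$. Its \emph{name} is $(c,|Q|)\in[N]^2$. Let $M=AC^2\ell$, and fix a strong $(N^2,M)$-selector on the set of names.

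\begin{algorithm}[ht]
\caption{Procedure $P_{i+1}$ at node $z$, where $H=H_i$ and $s=C^i$}\label{alg:vote}
\textbf{1. Explore.} Run $P_i$ for $R$ times, forwarding the inputs. In the first run, also send your label, and so learn your in-neighbors in $H$. In the other runs, also forward all lists of in-neighbors. Compute the \emph{view} $H_z=H[B^-_d(z)]$\;
\textbf{2. Vote.} For each $c\in Z(H_z)$, vote for the ticket $(c,Q)$, where $Q$ is the ball $B_1(c)$ in the graph $H_z$\;
\textbf{3. Count.} Run $P_i$ for $R$ times, forwarding the inputs and all votes with the labels of their voters. Become a holder of each ticket for which you know at least $s/(AC)$ distinct voters\;
\textbf{4. Spread.} Run $2C$ passes, with slots numbered $1,\dots,2CL$. Each slot has one \emph{block} for each set $J$ of the selector on names. A block of slot $j$ has one round for each set $F$ in row $j$ of the table. Transmit in this round if $z\in F$ and, at the beginning of the slot, you held a ticket $(c,Q)$ such that its name is in $J$ and $Q$ contains an owner of the slot. Send all your inputs and tickets. Become a holder of every ticket received\;
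\end{algorithm}

\subsection{Running Time on Arbitrary Networks}

We first analyze the voting protocol, and then show that its running time is optimal up to a factor $n^{o(1)}$.

\subsubsection{Upper Bound}

\begin{theorem}\label{thm:general}
For every $k\ge1$, the voting protocol spreads all rumors on every directed network in
\[
L\,n^{5/k}(\log n)^{O(k)}
\]
rounds. The implied constant does not depend on $k$.
\end{theorem}

The choice $k=\lceil\sqrt{\log n/\log\log n}\,\rceil$ balances the last two factors and gives the following bounds.

\begin{corollary}\label{cor:linear}
For $N=O(n)$, all rumors can be spread deterministically in $n\,2^{O(\sqrt{\log n\log\log n})}$ rounds. In particular, this bound holds for information gathering.
\end{corollary}

\begin{corollary}\label{cor:large}
For $n\le N\le n^{O(1)}$, all rumors can be spread deterministically in $\min\{N,n^2\}\cdot n^{o(1)}$ rounds.
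\end{corollary}

We prepare the proof with five facts about graphs and set systems. We often use the following covering argument, which is proved by choosing $j$ elements at random.
\begin{itemize}
\item[$(*)$] If each of $m$ sets contains at least a fraction $\alpha$ of a nonempty finite set $W$, and $m(1-\alpha)^j<1$, then some set of at most $j$ elements of $W$ meets all of them.
\end{itemize}
The first fact is a form of the classical ball growing argument~\cite{A85} in which the center moves.

\begin{fact}\label{fact:stable}
For every node $u$ and all integers $m\ge1$ and $q\ge2$, there are a node $y$ and an integer $a\ge m$ with $\dist(u,y)+a\le q\ell m$ such that
\[
|B_{a-m}(v)|\ge(1-1/q)\,|B_a(y)|\qquad\text{for all }v\in B_m(y).
\]
\end{fact}

\begin{proof}
Start with $(y,a)=(u,q\ell m)$. As long as some $v$ violates the inequality, replace $(y,a)$ by $(v,a-m)$. This does not increase $\dist(u,y)+a$. If we reached $a=0$, the ball $B_0(y)$ would have fewer than $n(1-1/q)^{q\ell}<1$ elements.
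\end{proof}

Note that the balls $B_{a-m}(v)$ are subsets of $B_a(y)$. Two applications give the node that will count the votes. The covering step is related to arguments for the radius of nonsplit graphs~\cite{FNW20}. Let $\kappa=4\ell^3$.

\begin{fact}\label{fact:funnel}
For every node $u$ and every integer $m\ge1$, there are nodes $y\in B_{\kappa m}(u)$ and $z$ with $B_m(y)\subseteq B^-_{\kappa m}(z)$.
\end{fact}

\begin{proof}
Let $m'=2\ell m$. Fact~\ref{fact:stable} for $u$, $m'$ and $q=2\ell$ gives $y'$ and $a'\ge m'$ with $\dist(u,y')+a'\le\kappa m$. For $v\in B_{m'}(y')$, the ball $B_{a'-m'}(v)$ misses at most a fraction $1/(2\ell)$ of $B_{a'}(y')$. So any $\ell$ of these balls have a common node.

Next, Fact~\ref{fact:stable} for $y'$, $m$ and $q=2$ gives $y$ and $a$ with $\dist(y',y)+a\le m'$. Hence $B_a(y)\subseteq B_{m'}(y')$ and $\dist(u,y)\le\kappa m$. For $v\in B_m(y)$, the ball $B_{a-m}(v)$ contains at least half of $B_a(y)$. By $(*)$, some $\ell$ or fewer nodes of $B_a(y)$ meet all these balls. By the first paragraph, these nodes all reach one node $z$ within distance $a'-m'$. Thus every $v\in B_m(y)$ satisfies $\dist(v,z)\le a+a'-m'\le\kappa m$.
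\end{proof}

The next fact turns approximate agreement on a set into exact agreement on a few elements. A \emph{family} consists of nonempty sets $Q_\pi\subseteq[N]$ with distinct indices $\pi\in[N]^3$. Two sets are \emph{$q$-similar} if $|Q\cap Q'|\ge(1-1/q)\max\{|Q|,|Q'|\}$.

\begin{fact}\label{fact:rep}
There are an integer $q=O(\ell^7)$ and a rule that chooses a representative $h(\pi)\in Q_\pi$ for each member of each family, such that the following holds.
\begin{enumerate}
\item[(a)] The element $h(\pi)$ depends only on $\pi$ and on the members that meet $Q_\pi$, with their indices.
\item[(b)] Any collection of pairwise $q$-similar members has $O(\ell^2)$ distinct representatives.
\end{enumerate}
\end{fact}

\begin{proof}
We use the following theorem of Rozho\v{n} and Ghaffari~\cite[Section~2.1]{RG20}. On undirected graphs with distinct identifiers from $[N]^3$, a deterministic algorithm in the LOCAL model computes in $O(\ell^7)$ rounds a coloring with $O(\ell)$ colors, such that any two vertices in the same connected component of a color class have distance $O(\ell^3)$ in the graph. (We may add isolated vertices to make the number of vertices exactly $N^3$.) Call these components \emph{clusters}. Thus, for some integer $\theta=O(\ell^7)$, the cluster of a vertex lies within distance $\theta$ of it, and is determined by the subgraph induced by the vertices within distance $\theta$ of it.

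Let $q=4\theta$. Apply the theorem to the graph on the indices in which two indices are adjacent if their sets are $q$-similar. Consider the sets $Q_0,\dots,Q_j$ along a path of length $j\le\theta$. Each has size at most $(1-1/q)^{-\theta}|Q_0|\le2|Q_0|$. Therefore
\begin{equation}\label{eq:half}
|Q_0\setminus Q_j|\le\sum_{i<j}|Q_i\setminus Q_{i+1}|\le\frac{2\theta|Q_0|}{q}=\frac{|Q_0|}2.
\end{equation}
So all sets of a cluster contain at least half of any one of them. By $(*)$, some $3\ell$ or fewer elements meet all sets of the cluster. Take the lexicographically first such set of elements, and let $h(\pi)$ be its least element in $Q_\pi$.

By~\eqref{eq:half}, all members within distance $\theta$ of $\pi$ meet $Q_\pi$. This gives (a). Pairwise similar members form a clique, which meets at most one cluster of each color. This gives (b).
\end{proof}

We now assign a center to every node. The assignment uses few centers, and all nodes with a large enough view compute the same center.

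\begin{fact}\label{fact:centers}
There are positive integers $r,A=\ell^{O(1)}$ and a rule that defines a map $p_H:V(H)\to V(H)$ for every directed graph $H$, such that the following holds.
\begin{enumerate}
\item[(a)] We have $p_H(u)\in B_r(u)$.
\item[(b)] If an induced subgraph $H'$ of $H$ contains $B^-_r(v)$ for all $v\in B_r(u)$, then $p_{H'}(u)=p_H(u)$.
\item[(c)] If $|B_1(v)|\ge s$ for all $v\in B_r(U)$, then $|p_H(U)|\le A\,|B_r(U)|/s$.
\end{enumerate}
\end{fact}

\begin{proof}
Take $q$ from Fact~\ref{fact:rep}, and let $\rho=q\ell$, $b=\kappa\rho$ and $r=3b$. As $N$ is large, $\rho\le N$. For each node $z$, each $y\in B^-_b(z)$ and each $1\le a\le\rho$, let $Q_{(z,y,a)}$ be the ball of radius $a$ around $y$ in the graph $H[B^-_b(z)]$. This is the ball as $z$ sees it. These sets form a family, to which we apply Fact~\ref{fact:rep}.

Call an index $(z,y,a)$ \emph{admissible} for $u$ if
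\[
\dist(u,y)+a\le2b,\qquad B_a(y)\subseteq B^-_b(z),
\]
and $|B_{a-1}(v)|\ge(1-1/q)|B_a(y)|$ for all $v\in B_1(y)$. In this case, $Q_{(z,y,a)}=B_a(y)\subseteq B_{2b}(u)$.

An admissible index exists. Indeed, Fact~\ref{fact:funnel} gives $y_0\in B_b(u)$ and $z$ with $B_\rho(y_0)\subseteq B^-_b(z)$. Then Fact~\ref{fact:stable} for $y_0$, $m=1$ and $q$ gives suitable $y$ and $a$, since $\dist(y_0,y)+a\le\rho\le b$. Let $\pi(u)$ be the lexicographically first admissible index, and put $p_H(u)=h(\pi(u))$. Part (a) is clear.

For (b), note that $H'$ contains $B_{3b}(u)$. So distances up to $3b$ from $u$, and all balls $B_a(y)$ with $\dist(u,y)+a\le2b$, are the same in $H$ and $H'$. If $B^-_b(z)$ meets $B_{2b}(u)$ in either graph, then $z\in B_{3b}(u)$. For such $z$, the set $B^-_b(z)$ and the subgraph it induces are the same in both graphs. Hence both graphs have the same admissible indices for $u$, and their families have the same members meeting $B_{2b}(u)$. Now Fact~\ref{fact:rep}(a) applies.

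For (c), let $U\ne\emptyset$ and $W=B_r(U)$. If $\pi(u)=(z,y,a)$ with $u\in U$, then $B_1(y)$ is a subset of $W$ with at least $s$ elements. By $(*)$, a set $W'$ of at most $\lceil\ell|W|/s\rceil$ nodes meets all these balls. Classify the indices $\pi(u)$ by $a$ and by a chosen node $v\in W'\cap B_1(y)$. All sets $B_a(y)$ in one class contain $B_{a-1}(v)$, which makes up at least a fraction $1-1/q$ of each of them. So they are pairwise $q$-similar. By Fact~\ref{fact:rep}(b), we get $|p_H(U)|=O(\rho\,|W'|\,\ell^2)=O(\rho\ell^3|W|/s)$.
\end{proof}

Finally, each voter thins out the centers so that it does not ask for any slot too often.

\begin{fact}\label{fact:ballot}
Every directed graph $H$ has a set $Z(H)$ of nodes such that the following holds.
\begin{enumerate}
\item[(a)] Every node lies in $B_1(c)$ for at most $\ell$ nodes $c\in Z(H)$.
\item[(b)] For every node $u$, the set $Z(H)$ meets $p_H(B_{2r\ell}(u))$.
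\end{enumerate}
\end{fact}

\begin{proof}
Let $Z_1=p_H(V(H))$. Given $Z_j$, choose a maximal collection of disjoint pairs $\{c,c'\}\subseteq Z_j$ with $B_1(c)\cap B_1(c')\ne\emptyset$. Put the unpaired nodes of $Z_j$ into $Z(H)$. For each pair, choose $v\in B_1(c)\cap B_1(c')$ and put $p_H(v)$ into $Z_{j+1}$. Make all choices lexicographically.

Since $|Z_{j+1}|\le|Z_j|/2$, the set $Z_{\ell+1}$ is empty. The unpaired nodes of one step have disjoint balls $B_1(c)$, which proves (a). For (b), let $u_1=u$, so that $p_H(u_1)\in Z_1$. If $p_H(u_j)\in Z_j$ is paired, let $u_{j+1}$ be the node chosen for its pair. Then $u_{j+1}\in B_{r+1}(u_j)$ and $p_H(u_{j+1})\in Z_{j+1}$. For some $j\le\ell$, the node $p_H(u_j)$ is unpaired.
\end{proof}

We can now fix the remaining parameters of the protocol:
\begin{equation}\label{eq:radii}
d_0=4r\ell,\qquad d=3\kappa d_0,\qquad R=3\kappa d.
\end{equation}
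As $R\ge d+1$, each node indeed learns its view in Step~1.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Fix a node $t$. Nodes without a path to $t$ have no influence on nodes with such a path. We may therefore delete them, and assume that every node has a path to $t$ in $G$. We show by induction on $i$ that in the graph $H_i$,
\begin{equation}\label{eq:claim}
\text{every node $x$ satisfies $t\in B_1(x)$ or $|B_1(x)|\ge C^i$.}
\end{equation}
Since $C^k\ge n$, the case $i=k$ says that $t$ receives all rumors. The case $i=0$ holds because $x\in B_1(x)$.

Assume~\eqref{eq:claim} for $i$, and consider a run of $P_{i+1}$. Let $s=C^i$. All balls refer to $H=H_i$ unless stated otherwise. Fix $x$ and let $W=B_R(x)$. After Step~1, all nodes of $W$ have the input of $x$. So we are done unless
\[
t\notin W\qquad\text{and}\qquad|W|<Cs,
\]
which we now assume. By~\eqref{eq:claim}, every $v\in B_{R-1}(x)$ then has $|B_1(v)|\ge s$. We proceed in three parts.

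\medskip\noindent
\emph{A large ticket gets a holder.}
We apply Fact~\ref{fact:funnel} twice. First, there are $y\in B_{\kappa d}(x)$ and $z^*$ such that $W_0=B_d(y)$ is contained in $B^-_{\kappa d}(z^*)$. Second, there are $y_0\in B_{\kappa d_0}(y)$ and $z_0$ with $B_{d_0}(y_0)\subseteq B^-_{\kappa d_0}(z_0)$. By~\eqref{eq:radii},
\[
B_{d_0}(y_0)\cup B_1(z_0)\subseteq W_0\qquad\text{and}\qquad B_d(W_0)\subseteq B_{R-1}(x)\subseteq W.
\]
Let $U=B_{2r\ell}(y_0)$. Then $B_{r+1}(U)\subseteq B_{d_0}(y_0)$, and Fact~\ref{fact:centers}(c) gives $|p_H(U)|\le AC$.

Consider a voter $z\in B_1(z_0)$. Since $r+\kappa d_0+1\le d$, its view contains $B^-_r(v)$ for all $v\in B_{d_0}(y_0)$. This has three consequences. The ball of radius $2r\ell$ around $y_0$ in $H_z$ is $U$. The maps $p_{H_z}$ and $p_H$ agree on $U$, by Fact~\ref{fact:centers}(b). For each $c\in p_H(U)$, the ball $B_1(c)$ is the same in $H_z$ and in $H$. By Fact~\ref{fact:ballot}(b), the node $z$ therefore votes for a ticket $(c,B_1(c))$ with $c\in p_H(U)$.

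There are at least $s$ such voters. So one ticket $\omega=(c,Q)$, with $c\in p_H(U)$ and $Q=B_1(c)$, gets at least $s/(AC)$ of their votes. All these voters lie in $W_0$, so their votes reach $z^*$ in Step~3. Thus $z^*$ becomes a holder of $\omega$. Note that $Q\subseteq W_0$ and $|Q|\ge s$.

Every voter for $\omega$ has $c$ in its view. Hence it lies in $B_d(c)\subseteq W$ and has the input of $x$ before it votes. Votes and tickets travel together with the inputs. So every holder of $\omega$ has the input of $x$.

\medskip\noindent
\emph{This ticket gets many blocks to itself.}
Let $v\in Q$. A node that votes for a ticket $(c',Q')$ with $v\in Q'$ has $v$ in its view, so it lies in $B_d(v)\subseteq W$. By Fact~\ref{fact:ballot}(a), it votes for at most $\ell$ such tickets. Hence at most
\[
\frac{\ell\,|W|}{s/(AC)}\le AC^2\ell=M
\]
tickets $(c',Q')$ with $v\in Q'$ have a holder anywhere in the network. Only these tickets are used in the private slots of $v$.

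No other ticket has the name of $\omega$. Indeed, every ticket $(c,Q')$ that receives a vote satisfies $Q'\subseteq B_1(c)=Q$, so $|Q'|=|Q|$ implies $Q'=Q$. By the choice of the selector on names, each private slot of $v$ thus has a block in which $\omega$ is the only ticket used. Fix one such block in each of these slots and call it \emph{good}. In its round for a set $F$, the transmitting nodes are exactly the nodes of $F$ that held $\omega$ at the beginning of the slot. There are $2C|Q|\ge2Cs$ good blocks, and they use distinct rows of the table.

\medskip\noindent
\emph{The ticket reaches $t$ or many nodes.}
Suppose that $t$ never holds $\omega$. Fix a simple path from $z^*$ to $t$ in the network $G$. For each good block, consider the holders of $\omega$ at the beginning of its slot. The \emph{frontier} of the block is the last node $w$ of the path that has a holder as an in-neighbor in $G$. The \emph{competitors} are the holders among the in-neighbors of $w$. The frontier is not a holder, since it is either $t$ or followed by another node of the path. For a fixed frontier, the set of competitors can only grow with time.

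Fix $w$ and an integer $j\ge0$. At most $2^j$ good blocks have frontier $w$ and a number of competitors in $[2^j,2^{j+1})$. To see this, suppose that there are more. Let $Y$ consist of $2^j$ competitors of the first such block, and let $X$ be the set of competitors of the last one. By Fact~\ref{fact:table}, the node $w$ receives $\omega$ in one of the first $2^j$ of these blocks. It then cannot be the frontier of the next one.

Let $X_w$ be the set of competitors of the last good block with frontier $w$. Summing over $j$, fewer than $2|X_w|$ good blocks have frontier $w$. The sets $X_w$ are disjoint, because for $u\in X_w$ the node $w$ is the last out-neighbor of $u$ on the path. Hence $2Cs<2\sum_w|X_w|$, and $\omega$ has more than $Cs$ holders. This proves~\eqref{eq:claim} for $i+1$.

\medskip
Finally, let $T_i$ be the duration of $P_i$. Step~4 has $2CL\le N^3$ slots, each with $O(M^2\ell)$ blocks of $O(\ell^2)$ rounds. So $T_0=0$ and
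\[
T_{i+1}\le2R\,T_i+L\,C^5\ell^{O(1)}.
\]
With $R=\ell^{O(1)}$ and $C\le2n^{1/k}$, we obtain $T_k\le L\,n^{5/k}(\log n)^{O(k)}$.
\end{proof}

\subsubsection{Lower Bound}

Both upper bounds are close to optimal for every polynomial label range. This follows from a classical bound of Bassalygo on superimposed codes (see~\cite{DR82}), whose short proof we include.

\begin{theorem}\label{thm:lower}
Let $2\le n\le N$. Every deterministic protocol needs at least $\min\{N-1,\binom n2\}$ rounds to spread all rumors on some star with at most $n$ nodes whose edges point to the center.
\end{theorem}

\begin{proof}
Suppose that $T$ rounds suffice on all such stars. Give the center the label $N$, and fix a rumor for each label. A leaf never receives a message. So the set $E_v\subseteq[T]$ of rounds in which a leaf $v\in[N-1]$ transmits depends only on $v$. Each leaf must at some time be the only leaf that transmits. Hence no set $E_v$ is contained in the union of $n-2$ or fewer other such sets.

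We show by induction on $j$ that if none of $m$ sets is contained in the union of $j$ or fewer others, then their union has at least $\min\{m,\binom{j+2}2\}$ elements. For $j=0$, this holds because the sets are nonempty. Let $j\ge1$. If every set has an element that lies in no other set, the union has at least $m$ elements. Otherwise, take a set each of whose elements lies in some other set. It has at least $j+1$ elements. Discard it and delete its elements from the other sets. The remaining $m-1$ sets satisfy the hypothesis for $j-1$. So the original union has at least
\[
j+1+\min\Bigl\{m-1,\binom{j+1}2\Bigr\}\ge\min\Bigl\{m,\binom{j+2}2\Bigr\}
\]
elements. The theorem follows with $m=N-1$ and $j=n-2$.
\end{proof}

\end{document}
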